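# The Fila–King conjecture for the energy-critical heat equation, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fila and King conjectured the large-time growth and decay rates of radial threshold solutions of the energy-critical heat equation. We prove the conjecture in all dimensions $n\ge3$, for every threshold solution, and without assuming radial symmetry or finite energy.

## 1. Introduction

Let $n\ge3$, $k=\frac{n-2}2$ and $p=\frac{n+2}{n-2}$. We study nonnegative solutions of
$$u_t=\Delta u+u^p\qquad\text{in }\mathbb R^n. \tag{1}$$
The positive steady states are the bubbles
$$W_{\lambda,\xi}(x)=c_n\lambda^k(\lambda^2+|x-\xi|^2)^{-k},\qquad c_n=(n(n-2))^{k/2},\qquad W=W_{1,0}.$$

Let $g\ge0$ be bounded, continuous and not identically zero. Assume one of the following.

* **Fast decay:** $g=O(|x|^{-\gamma})$ for some $\gamma>\max(2,k)$. Put $m(t)=1$.
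* **Slow decay:** $|x|^\gamma g(x)\to A\in(0,\infty)$ as $|x|\to\infty$, where $k<\gamma\le2$. This forces $n\le5$. Put $m(t)=t^{1-\gamma/2}$ if $\gamma<2$, and $m(t)=\log t$ if $\gamma=2$.

Let $u_\alpha$ solve (1) with initial value $\alpha g$, and let $\alpha^*=\sup\{\alpha:u_\alpha\text{ is global}\}$. The *threshold solution* is $u_{\alpha^*}$. Define $\varphi(t)$ by the table.

| | $k<\gamma<2$ | $\gamma=2$ | fast decay |
|---|---|---|---|
| $n=3$ | $t^{(\gamma-1)/2}$ | $t^{1/2}/\log t$ | $t^{1/2}$ |
| $n=4$ | $t^{-(2-\gamma)/2}\log t$ | $1$ | $\log t$ |
| $n=5$ | $t^{-3(2-\gamma)/2}$ | $(\log t)^{-3}$ | $1$ |
| $n\ge6$ | | | $1$ |

**Theorem.** *The threshold solution is global. There are $\lambda(t)>0$ and $\xi(t)\in\mathbb R^n$ such that*
$$\|u_{\alpha^*}(t)-W_{\lambda(t),\xi(t)}\|_{p+1}\to0,\qquad\text{and}\qquad C_*:=\lim_{t\to\infty}\frac{\|u_{\alpha^*}(t)\|_\infty}{\varphi(t)}\ \text{ exists in }(0,\infty).$$
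*For slow decay, $C_*=C(n,\gamma)(\alpha^*A)^{-1}$ if $n=3,4$, and $C_*=C(\gamma)(\alpha^*A)^{-3}$ if $n=5$. For $\alpha<\alpha^*$, $\|u_\alpha(t)\|_{p+1}\to0$.*

For positive radial $g$ with $|x|^\gamma g\to A>0$ and $\gamma>k$, these rates are Conjecture 1.1 of Fila and King [FK].

### Previous results

*Examples* with the predicted rates were constructed by gluing: for $n=3$, $\gamma>1$ in [dPMW]; for $n=4$, $\gamma>2$ in [WZZ]; for $n=5$ in [LWZZ]; and for $n=6$ in [WZ]. Using such examples and [GV], Quittner and Souplet [QS] showed for $n=3,4$ that threshold solutions are global and unbounded for a class of radially nonincreasing, compactly supported data.

*Radial* $\dot H^1$-bounded solutions were classified by K. Kim and Merle [KM1] for $n\ge7$; see Jeong and T. Kim [JK] for $n=6$. For $n=3,4,5$, T. Kim [Ki] proved that they carry at most one bubble, and left the law of its scale open.

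*Without symmetry*, the dynamics near $W$ were classified in [CMR] for $n\ge7$ and in [Ha] for $n=6$. Multi-bubble rigidity results for $n\ge7$ are in [KM2]. Aryan [Ar] proved soliton resolution for nonnegative finite-energy solutions, which does not determine the number of bubbles or their scales.

The Theorem gives global existence, the number of bubbles and the exact rate for all threshold solutions. To our knowledge, the rates for $n=3,4,5$ are new even for general radial data.

### Method

We follow the idea Wang and Wei [WW] introduced for finite-time blow-up when $n\ge7$: run the gluing construction in reverse. One locates the bubbles of an arbitrary positive solution, imposes orthogonality conditions, and uses positivity to constrain the equation for the scales. We do not use the statements of [WW]. Controlling modulation errors by the dissipation follows [CMR, KM1], and we normalize the scaling mode by its tail as in [Ki].

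The main new step is to test the equation for $u^\theta$, with $\theta<1$, against the scaling mode of each bubble. The sum of these functionals is almost monotone for any configuration of bubbles. A virial identity bounds the size of the configuration, and together the two leave room for only one bubble. The same functional with $\theta=1$ then gives the rate.

### Standard tools

Write $f^{\lambda,\xi}(y)=\lambda^kf(\xi+\lambda y)$. We call $(\lambda,\xi)$ a *frame*, and measure distances between frames in the hyperbolic metric of the upper half-space.

* **(T1)** [CGS, Tr] A nonnegative $H^1_{loc}$ solution of $-\Delta U=U^p$ on $\mathbb R^n$ is $0$ or some $W_{\lambda,\xi}$.
* **(T2)** [BE] The kernel of $\mathcal L=\Delta+pW^{p-1}$ in $\dot H^1$ is spanned by $Z_0=\partial_\lambda W_{\lambda,0}|_{\lambda=1}$ and $Z_i=\partial_iW$, $1\le i\le n$.
* **(T3)** [Ge] A bounded sequence $f_\nu$ in $\dot H^1$ has a subsequence with profiles $U^j$, which are weak limits in mutually diverging frames, such that $\sum\|\nabla U^j\|_2^2\le\liminf\|\nabla f_\nu\|_2^2$ and $\|f_\nu\|_{p+1}^{p+1}\to\sum\|U^j\|_{p+1}^{p+1}$. The first inequality holds for weak limits in any mutually diverging frames.
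* **(T4)** [We] Bounded data that are small in $L^{p+1}$ give global solutions. Every global nonnegative solution satisfies $s^{k/2}e^{s\Delta}u(t)\le C(n)$ for all $s>0$ and $t\ge0$. In particular $0<\alpha^*<\infty$.
* **(T5)** [GK] If $u$ is global and $0<t_1\le t-\rho^2<t\le T$, then
$$\int_{t-\rho^2}^t\int_{B_\rho(x)}u^{p+1}\le C\rho^2, \tag{2}$$
where $C$ depends only on $n$, $T$ and $\|u(t_1)\|_{C^1}$. This is the $L^{p+1}$ bound in similarity variables centred at $(x,t+\rho^2)$.

## 2. A priori estimates

Fix $0<\alpha\le\alpha^*$. Let $u=u_\alpha$, let $T_*$ be its maximal existence time, and fix $t_1\in(0,T_*)$. Constants may depend on $u$. For fast decay, decrease $\gamma$ so that $\gamma<n$. Put $\beta=(\gamma-k)/2>0$.

Since $u$ is a limit of global solutions, (T4) gives
$$\int_{B_\rho(x)}u(t)\lesssim\rho^{n-k}\qquad\text{for all }x,\rho\text{ and }t<T_*. \tag{3}$$

Let $h_0$ be $\alpha g$ multiplied by a cutoff that vanishes on $B_R$ and equals $1$ outside $B_{2R}$. Let $h$ solve (1) with data $h_0$. We have $e^{t\Delta}h_0\lesssim(R+|x|+\sqrt t)^{-\gamma}$, so $\int_0^\infty\|e^{t\Delta}h_0\|_\infty^{p-1}dt\to0$ as $R\to\infty$. For large $R$, the function $e^{t\Delta}h_0$ multiplied by a suitable function of $t$ with values in $[1,2]$ is therefore a supersolution. With interior estimates this gives
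$$h+\sqrt t|\nabla h|+t|h_t|\lesssim(R+|x|+\sqrt t)^{-\gamma},\qquad \|h\|_{p+1}+t\|h_t\|_{p+1}\lesssim(R^2+t)^{-\beta}. \tag{4}$$

The function $v=u-h\ge0$ has compactly supported data. It and its derivatives thus have Gaussian decay on compact subintervals of $(0,T_*)$. It solves
$$v_t=\Delta v+F_v,\qquad F(v,h)=\int_0^v\big((h+\sigma)^p-h^p\big)d\sigma.$$
Both $F-\frac{v^{p+1}}{p+1}$ and $vF_v-v^{p+1}$ are nonnegative and $O(v^ph+v^2h^{p-1})$. Also $0\le F_h\lesssim v^p+h^p$, and $F_h\lesssim v^p+v^2h^{p-2}$ when $p\ge2$. Put
$$E=\tfrac12\|\nabla v\|_2^2-\int F,\qquad P=\int v^{p+1},\qquad d(t)=\|v_t\|_2+t^{-1/2-\beta}.$$
By (4), $\|u_t(t)\|_{L^2(B_{\sqrt t}(x))}\lesssim d(t)$ for all $x$.

**Lemma 1.** *We have $d\in L^2(t_1,T_*)$. If $T_*=\infty$, then $\|v\|_2=o(\sqrt t)$ and $\sup_{t\ge t_1}\|\nabla v\|_2<\infty$.*

*Proof.* We use Levine's concavity method [Le]. First suppose that $u$ is global. With $\varepsilon(t)=t^{-1}(R^2+t)^{-\beta}$,
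$$E'=-\|v_t\|_2^2-\int F_hh_t\le-\|v_t\|_2^2+C\varepsilon(1+P). \tag{5}$$
Fix $\sigma\in(2,p+1)$. For large $R$,
$$c(\|\nabla v\|_2^2+P)\le\int vv_t+\sigma E+1. \tag{6}$$
Let $\mathcal B(t)=\int_{t_1}^t\|v_t\|_2^2$, so that $\|v\|_2\le C_R+\sqrt{t\mathcal B}$. We have $\varepsilon\in L^1(t_1,\infty)$, and $\|\sqrt t\,\varepsilon\|_{L^2(t_1,\infty)}\to0$ as $R\to\infty$. Hence (5) and (6) give
$$E+\mathcal B\le C_R+o_R(1)\mathcal B+C\int_{t_1}^t\varepsilon E_+ .$$
Fix $R$ large. By Gronwall's inequality and (6), $E\le C$ and $\int vv_t\ge\sigma'\mathcal B-C$ for some $\sigma'>2$.

Suppose $\mathcal B$ exceeds a sufficiently large constant at some time. From then on, $V=\int_{t_1}^t\|v\|_2^2$ satisfies $V''\ge(4+c)\mathcal B$. Since $(V'-V'(t_1))^2\le4V\mathcal B$ and $V'\to\infty$, eventually $VV''\ge(1+c')V'^2$. Then $V^{-c'}$ is positive, decreasing and concave on a half-line, which is impossible.

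So $\mathcal B$ is bounded. The choice of $R$ and the bound are uniform in $\alpha$. Letting $\alpha\uparrow\alpha^*$ proves the first claim in all cases.

Now let $T_*=\infty$. Then $\|v\|_2=o(\sqrt t)$ and $\liminf\sqrt t\|v_t\|_2=0$, so (6) gives $\liminf\|\nabla v\|_2<\infty$. We conclude in the spirit of Ishiwata [Is]. If $\|\nabla v\|_2$ is unbounded, then for any large $K$ there are $t_\nu\to\infty$ with $\|\nabla v(t_\nu)\|_2^2=K$.

Let $U\ne0$ be a profile of $v(t_\nu)$, at scale $\ell_\nu$. Then $\ell_\nu\lesssim\|v(t_\nu)\|_2=o(\sqrt{t_\nu})$, so the dissipation on $[t_\nu-\ell_\nu^2,t_\nu]$ tends to zero. The parabolic rescalings of $v$ therefore converge to $U$ in $L^2_{loc}$. Since $v_t-\Delta v\ge v^p$, Fatou's lemma gives $-\Delta U\ge U^p$, and hence $\int U^{p+1}\le\|\nabla U\|_2^2$. By (T3), $P\le K+o(1)$ along a subsequence. So $E\ge K/n-o(1)$, contradicting $E\le C$. ∎

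Consequently (2) holds with a single constant whenever $t_1\le t-\rho^2<t<T_*$. If $T_*=\infty$, this follows from Lemma 1. Otherwise, apply (T5) to the approximating global solutions.

## 3. Tracking the bubbles

Call a sequence $(t_\nu,\ell_\nu,x_\nu)$ *admissible* if $t_\nu\to T_*$ and $\ell_\nu/\sqrt{t_\nu}\to0$. Put
$$u_\nu(y,\tau)=\ell_\nu^ku(x_\nu+\ell_\nu y,t_\nu+\ell_\nu^2\tau),\qquad\Sigma_K=B_K\times[-K^2,0].$$

**Lemma 2.** *Along a subsequence, $u_\nu\to U$ in $C([-K^2,0];L^2(B_K))$ for every $K$, where $U$ is $0$ or some $W_{\lambda,\xi}$. If $U\neq0$, then $u_\nu(\cdot,0)$ is locally uniformly bounded away from zero. If $u_\nu$ is bounded on every $\Sigma_K$, then $u_\nu(\cdot,0)\to U$ in $C^1_{loc}$.*

*Proof.* We have $\partial_\tau u_\nu\to0$ in $L^2(\Sigma_K)$, and $u_\nu$ is bounded in $L^{p+1}(\Sigma_K)$ by (2). On a suitable time slice, elliptic estimates bound $u_\nu$ in $W^{2,(p+1)/p}(B_{K/2})\subset H^1(B_{K/2})$. This gives the convergence, to a time-independent limit in $H^1_{loc}$. By interpolation the convergence also holds in $L^p_{loc}$, so (T1) applies.

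The lower bound follows from $u_\nu(0)\ge e^\Delta u_\nu(-1)$. The last claim is parabolic regularity. ∎

Fix a nonzero radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$. Put $s_0(t)=t$ if $T_*=\infty$, and $s_0(t)=T_*-t$ otherwise.

**Proposition 3.** *There are finitely many $C^1$ curves $(\lambda_j,\xi_j)$, $1\le j\le N$, defined for $t$ near $T_*$, with the following properties as $t\to T_*$.*

(a) *We have $u^{\lambda_j,\xi_j}\to W$ in $L^2_{loc}$, $\lambda_j=o(\sqrt{s_0})$, $|\lambda_j'|+|\xi_j'|\lesssim d$, and*
$$\int(u^{\lambda_j,\xi_j}-W)\,\eta Z_i=0,\qquad0\le i\le n. \tag{7}$$

(b) *Different curves diverge from one another.*

(c) *If an admissible sequence $u_\nu$ is unbounded on some $\Sigma_K$, then, along a subsequence and for some $j$, we have $\lambda_j(t_\nu)=o(\ell_\nu)$ and $|\xi_j(t_\nu)-x_\nu|=O(\ell_\nu)$.*

(d) *If $T_*<\infty$, then $N\ge1$. If $T_*=\infty$, then $\|u-\sum_jW_{\lambda_j,\xi_j}\|_{p+1}\to0$.*

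*Proof.* Near $(1,0)$, the map $(\lambda,\xi)\mapsto\big(\int(f^{\lambda,\xi}-W)\eta Z_i\big)_i$ depends continuously in $C^1$ on $f\in L^2(B_2)$. For $f=W$, its derivative at $(1,0)$ is invertible. Choose $\epsilon_0>0$ so small that:

* if $\|f-W\|_{L^2(B_2)}\le\epsilon_0$, the map is injective, with uniformly invertible derivative, on a fixed neighbourhood of $(1,0)$;
* $W$ is the only nonnegative steady state within this distance of $W$ that satisfies the orthogonality conditions.

Call $(\lambda,\xi)$ a *bubble frame at time $t$* if $\lambda<\epsilon_1\sqrt t$, (7) holds, and $\|u^{\lambda,\xi}-W\|_{L^2(B_2)}\le\epsilon_0$. By Lemma 2, we can choose $\epsilon_1$ and $t_2$ so that this norm is then automatically at most $\epsilon_0/2$ for $t\ge t_2$.

By the implicit function theorem, each bubble frame continues uniquely, forwards and backwards in $[t_2,T_*)$, with $|\lambda'|+|\xi'|\lesssim d$. Since $u$ is bounded on compact time intervals, the continuation can stop only if $\lambda$ reaches $\epsilon_1\sqrt t$.

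If $T_*=\infty$, this does not happen for large $t_2$, since $\lambda\lesssim\|v\|_2=o(\sqrt t)$. If $T_*<\infty$, increase $t_2$ so that the total variation of $\lambda$ is less than $\epsilon_1\sqrt{t_2}/2$. In both cases, every bubble frame with $\lambda/\sqrt t$ small enough lies on a curve defined on all of $[t_2,T_*)$.

There are finitely many such curves, because the bubble frames at time $t_2$ are uniformly separated and lie in a compact set. If $T_*<\infty$, each $\lambda$ has a limit at $T_*$, and we keep only the curves with limit $0$. For these, $\lambda\lesssim\int_t^{T_*}d=o(\sqrt{T_*-t})$.

Lemma 2 now gives (a). If two curves stayed at bounded distance along a sequence of times, (a) would force their distance to zero. Local uniqueness would then make them coincide. This proves (b).

The implicit function theorem also gives:

(∗) *An admissible sequence with nonzero limit stays, along a subsequence, at bounded distance from one of the curves.*

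For (c), maximize $(2K-\max(|y|,\sqrt{-\tau}))^ku_\nu$ over $\Sigma_{2K}$. Rescale at the maximum point so that the value there is $1$. The new sequence is admissible, has scale $o(\ell_\nu)$, and is bounded by $2^k$ on expanding cylinders. Its limit is therefore nonzero, and (∗) gives a curve $j$. Between the selected time and $t_\nu$, the parameters of this curve change by $O(\int d)=o(\ell_\nu)$. This proves (c).

If $T_*<\infty$, choose points with $u(x_\nu,t_\nu)\to\infty$, let $\ell_\nu\to0$ slowly, and apply (c) to get $N\ge1$.

If $T_*=\infty$, then $v-\sum W_{\lambda_j,\xi_j}$ is bounded in $\dot H^1$. Its weak limit in a frame at bounded distance from a curve is zero, by (a) and (b). A nonzero weak limit in a frame diverging from all the curves would have scale $O(\|v\|_2)=o(\sqrt t)$, contradicting (∗). So (T3) and (4) give (d). ∎

## 4. A monotonicity formula

### 4.1 The identity

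Fix one curve and drop its index. For $0<\theta\le1$ put
$$r=|x-\xi|,\quad\varrho=(\lambda^2+r^2)^{1/2},\quad w=W_{\lambda,\xi},\quad\zeta=1-\frac{2\lambda^2}{\varrho^2},\quad q=\Big(\frac uw\Big)^\theta,$$
$$b=(2-\theta)(n-2),\quad\kappa=4-n+k\theta,\quad\psi=\zeta\varrho^{-b},\quad\omega=\varrho^{-b}w^\theta=c_n^\theta\lambda^{k\theta}\varrho^{-4k}.$$
By (3) and Jensen's inequality,
$$\int_{\rho<r<2\rho}r^{-b}u^\theta\lesssim\rho^\kappa. \tag{8}$$
The function $\lambda\partial_\lambda w=k\zeta w$ solves the linearized equation, so
$$\operatorname{div}(\omega\nabla\zeta)+(p-1)\omega w^{p-1}\zeta=0. \tag{9}$$

With $z=\log(u/w)$, equation (1) reads
$$u_t/u=w^{-2}\operatorname{div}(w^2\nabla z)+|\nabla z|^2+u^{p-1}-w^{p-1}.$$
Multiplying by $\theta\omega q$ gives
$$\varrho^{-b}\partial_t(u^\theta)=\operatorname{div}(\omega\nabla q)+(p-1)\omega w^{p-1}(q-1)+Q, \tag{10}$$
where
$$Q=\frac{4(1-\theta)}\theta\,\omega|\nabla\sqrt q|^2+\omega w^{p-1}\Big[\theta\big(q^{1+(p-1)/\theta}-q\big)-(p-1)(q-1)\Big].$$
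The bracket is nonnegative by convexity, and is $O((q-1)^2)$ near $q=1$.

Let $S$ be a parameter and $s=S-t>0$. We use the following weights $\chi(r,t)$:
$$\chi=\begin{cases}s^{(n-4)/2}e^{-r^2/4s},&n=3,4,\quad0<\theta\le1,\\ 1,&n\ge5,\quad\theta=\frac12,\\ \frac2{\sqrt\pi}\int_{r^2/4s}^\infty\sqrt\sigma e^{-\sigma}d\sigma,&n=5,\quad\theta=1.\end{cases}$$
Each is nonincreasing in $r$ and solves $\chi_t+\chi_{rr}+\frac{3-n}r\chi_r=0$. Write $\chi_0=\chi(0,t)$. We have $\kappa<0$ in the second case and $\kappa>0$ in the other two.

Define
$$J=\int\psi\,(u^\theta-w^\theta)\chi\,dx+\Phi(\lambda,t),\qquad\partial_\lambda\Phi=\int\psi\chi\,\partial_\lambda(w^\theta)\,dx.$$
Here $\Phi$ vanishes at $\lambda=0$ if $\kappa>0$, and at $\lambda=\infty$ if $\kappa<0$.

Differentiate $J$, using (9), (10) and the equation for $\chi$. The term from $\partial_\lambda(w^\theta)$ cancels against $\partial_\lambda\Phi$, and the term from $\partial_\xi(w^\theta)$ vanishes by symmetry. We obtain
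$$J'=\int\zeta\chi Q+\Phi_t+\mathcal R+\int(u^\theta-w^\theta)\big(\lambda'\chi\,\partial_\lambda\psi-\xi'\cdot\nabla(\psi\chi)\big), \tag{11}$$
$$\mathcal R=\int\omega(q-1)\frac{\lambda^2}{\varrho^2}\frac{\chi_r}r\Big(4k\zeta+\frac{8r^2}{\varrho^2}\Big).$$
To justify this, insert a spatial cutoff, move all derivatives off $q$ in the divergence term, and integrate in time. The cutoff errors vanish by Gaussian decay or by (8). The $Q$ term converges monotonically outside $\{r\le\lambda\}$. Thus $J$ is locally absolutely continuous, and (11) holds almost everywhere.

Let $G=(r/\varrho)^{4k}\zeta^2$. Then $G(0)=0$, $G(\infty)=1$ and $|G_r|\lesssim\lambda^2\varrho^{-3}$. With $C_\theta=k\theta c_n^\theta|\mathbb S^{n-1}|$,
$$\partial_\lambda\Phi=C_\theta\lambda^{k\theta-1}\int_0^\infty Gr^{3-n}\chi\,dr,\qquad\partial_\lambda\Phi_t=C_\theta\lambda^{k\theta-1}\int_0^\infty G_rr^{3-n}\chi_r\,dr. \tag{12}$$
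The second formula uses one integration by parts.

Finally, $|\partial_\lambda\psi|\lesssim\lambda\varrho^{-b-2}$. So for $\kappa>0$,
$$J=\int\psi u^\theta\chi-\int_0^\lambda\!\!\int w^\theta\chi\,\partial_\lambda\psi\,dx\,d\lambda=\int\psi u^\theta\chi+O(\chi_0\lambda^\kappa). \tag{13}$$

### 4.2 Summing over the bubbles

Let $\theta<1$, and assume $s\ge s_0(t)$ when $n\le4$. Constants may depend on $\theta$, and all estimates are uniform in $s$. For the $j$-th curve, denote the functional by $J_j$ and put
$$M_j=\int\omega q\chi,\qquad D_j=\int\omega\chi\big(|\nabla\sqrt q|^2+\varrho^{-2}(\sqrt q-1)^2\big),$$
$$\mathcal C_j=\int_{r<3\lambda}\big(Q+\omega\varrho^{-2}(\sqrt q-1)^2\big).$$

For $r\ge3\lambda$ we have $\zeta\ge4/5$ and
$$\operatorname{div}\big((x-\xi)\omega\chi\varrho^{-2}\big)\le\omega\chi\varrho^{-2}\big(2-n+(2n-2)\lambda^2\varrho^{-2}\big)\le-\tfrac12\omega\chi\varrho^{-2}.$$
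Multiplying this divergence by $(\sqrt q-1)^2$ and integrating by parts gives a Hardy inequality. It yields
$$\int\zeta\chi Q\ge cD_j-C\chi_0\mathcal C_j. \tag{14}$$

The next lemma absorbs the core term. If a smaller bubble lies in the core, its own $D_i$ dominates the loss.

**Lemma 4.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for $t$ near $T_*$,*
$$\chi_0\mathcal C_j\le\epsilon\sum_iD_i+C_\epsilon\chi_0\lambda_j^\kappa d^2.$$

*Proof.* Suppose this fails along $t_\nu\to T_*$ with $C_\epsilon=\nu$. Divide $\chi$ by $\chi_0$, and rescale so that $(\lambda_j,\xi_j)=(1,0)$. The quantities $\mathcal C_j$, $D_i$ and $\lambda_j^\kappa d^2$ scale alike. We then have $\chi\to1$ locally uniformly, and
$$\sum_iD_i\lesssim\mathcal C_j,\qquad d^2=o(\mathcal C_j).$$
By Lemma 2, $u$ is locally bounded away from zero. Testing (10) with a cutoff in $B_4$ gives $\mathcal C_j\lesssim1+d$. So $\mathcal C_j$ and all the $D_i$ are bounded.

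Suppose the rescaled solutions were unbounded on some $\Sigma_K$. Proposition 3(c) would give $i$ with $\lambda_i\to0$ and $\xi_i$ bounded. Since $b+2>n$,
$$D_i\ge\int_{B_1(\xi_i)}\chi\,\varrho_i^{-b-2}\big(u^{\theta/2}-w_i^{\theta/2}\big)^2\to\infty,$$
a contradiction. Hence $q\to1$ in $C^1_{loc}$.

The functions $f_\nu=(q-1)/\sqrt{\mathcal C_j}$ are bounded in $H^1_{loc}$, because $D_j\lesssim\mathcal C_j$. Both $\partial_t(u^\theta)/\sqrt{\mathcal C_j}$ and $Q/\sqrt{\mathcal C_j}$ tend to zero in $L^2_{loc}$. By (10), a subsequence converges strongly in $H^1_{loc}$ to some $f$ with $\mathcal L(Wf)=0$.

The bound on $D_j$ gives $Wf\in\dot H^1$, and (7) gives $\int Wf\eta Z_i=0$. So $f=0$ by (T2). This contradicts $\mathcal C_j\lesssim\|q-1\|_{H^1(B_3)}^2$. ∎

From now on $J$, $M$ and $D$ denote the sums over $j$.

**Proposition 5.** *Let $N\ge1$. As $t\to T_*$:*

(i) *If $n\ge5$ and $\theta=\frac12$, then $-J=(c+o(1))\sum\lambda_j^\kappa$ and $J'\ge c'D-Cd^2|J|$, with $c,c'>0$.*

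(ii) *If $n\le4$ and $\theta<1$, then $J=(1+o(1))M\lesssim s^{k\theta/2}$ and $J'\ge cD-\big(Cd^2+o(1)/s\big)J$. The relation $J=(1+o(1))M$ also holds for $\theta=1$.*

*Proof.* Proposition 3(a) gives $\chi_0\lambda_j^\kappa\lesssim M_j$.

We first bound the last term of (11). Write $|q-1|=|\sqrt q-1|(\sqrt q+1)$ and use $\int\omega\lambda^2\varrho^{-2}\lesssim\lambda^\kappa$. By Cauchy–Schwarz, the $\lambda'$ part is $O(d\sqrt{D_jM_j})$.

For the $\xi'$ part, $\int w^\theta\nabla(\psi\chi)=0$ by symmetry. Moreover $w^\theta\nabla(\psi\chi)=\nabla H$ for a radial function $H$ with
$$|H|\lesssim\int_r^\infty\omega\,(\chi/\varrho+|\chi_r|)\,dr\lesssim\omega\chi.$$
So this part is $O(d\int\omega\chi|\nabla q|)=O(d\sqrt{D_jM_j})$.

Summing over $j$ and using (14) and Lemma 4,
$$J'\ge cD-Cd^2M-\sum_j(|\Phi_t|+|\mathcal R|).$$

In case (i), $\Phi_t=\mathcal R=0$ and $\Phi=-c\lambda^\kappa$. By (8), $\int_{r>K\lambda}\omega(1+q)\lesssim(K\lambda)^\kappa$. Together with Proposition 3(a), this gives $M_j\lesssim\lambda_j^\kappa$ and $J_j=\Phi+o(\lambda_j^\kappa)$.

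In case (ii), $\int\omega=\infty$, so Fatou's lemma gives $\chi_0\lambda_j^\kappa=o(M_j)$. For each $K$,
$$\int\omega(1+q)\lambda^2\varrho^{-2}\chi\le C_K\chi_0\lambda^\kappa+K^{-2}M_j.$$
This integral is therefore $o(M_j)$. Now (13) gives $J_j=(1+o(1))M_j$, and this step also works for $\theta=1$.

Since $|\chi_r|/r=\chi/2s$, we get $\mathcal R=o(M_j)/s$, and (12) gives $|\Phi_t|\lesssim\chi_0\lambda^\kappa/s$. Finally, (8) gives $M\lesssim\chi_0s^{\kappa/2}=s^{k\theta/2}$. ∎

**Corollary 6.** $T_*=\infty$.

*Proof.* Otherwise $N\ge1$ and $\lambda_j\to0$. If $n\ge5$, then (i) and Gronwall's inequality bound $\sum\lambda_j^\kappa$, although $\kappa<0$. If $n\le4$, take $\theta=\frac12$ and $S=T_*$. Integrating (ii) gives $J\gtrsim_\epsilon s^\epsilon$ for every $\epsilon>0$, which contradicts $J\lesssim s^{k/4}$. ∎

## 5. The size of the configuration

Put $L(t)=m(t)^{1/(2-k)}$ if $n\le5$, and $L=1$ if $n\ge6$. Since $\gamma>k$, we have $L\lesssim t^{1/2-c_0}$ for some $c_0>0$.

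**Lemma 7.** *For large $t$, $\|v\|_2+\sum_j(\lambda_j+|\xi_j|)\lesssim L(t)$. If $n\le5$, then also*
$$\int_T^{2T}\||x|v_t\|_2^2\,dt\lesssim L(T)^2,\qquad\int F_h|h_t|\lesssim L^2/t^2.$$

*Proof.* Put $Y=\||x|\nabla v\|_2^2$ and
$$I_0=\int|x|^2\Big(\frac{|\nabla v|^2}2-\frac{v^{p+1}}{p+1}\Big)-k\|v\|_2^2.$$

*Coercivity.* Since $W>0$ solves $-\Delta W=W^{p-1}W$, we have $\int W^{p-1}f^2\le\|\nabla f\|_2^2$. It follows that, uniformly in $f\in\dot H^1$,
$$\int v^{p-1}f^2\le(1+o(1))\|\nabla f\|_2^2.$$
Indeed, $v^{p-1}-\sum W_{\lambda_j,\xi_j}^{p-1}\to0$ in $L^{n/2}$ by Proposition 3. Given a normalized sequence $f_\nu$, apply the inequality for $W$ to its weak limits in the $N$ frames, and sum using (T3).

Take $f=|x|v$, for which $\|\nabla f\|_2^2=Y-(n-1)\|v\|_2^2$. Hardy's inequality gives $\|v\|_2^2\le4Y/n^2$. Hence, for large $t$,
$$I_0\ge\frac Yn-\frac kn\|v\|_2^2-o(Y)\ge\frac Y{2n},\qquad\sum_j(\lambda_j^2+|\xi_j|^2)\lesssim\int|x|^2v^{p+1}\lesssim Y.$$
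It remains to bound $Y$. Let $\Lambda v=kv+x\cdot\nabla v$, so that $\int\Delta v\,\Lambda v=0$.

*The case $n\ge6$.* Since $p\le2$, the function $f=F_v-v^p$ satisfies $0\le f\le pvh^{p-1}$. By (4),
$$I_0'=-\int|x|^2v_t(v_t-f)-2\int f\Lambda v\le\tfrac14\||x|f\|_2^2+2\|f\|_2\|\Lambda v\|_2\lesssim t^{-\gamma/k}I_0.$$
As $\gamma>k$, $I_0$ is bounded.

*The case $n\le5$.* Define $I$ like $I_0$, with $F$ in place of $v^{p+1}/(p+1)$. Then $|I-I_0|\le o(1)\||x|v\|_{p+1}^2=o(Y)$, and
$$I'+\||x|v_t\|_2^2=-2\int(kvF_v-nF-F_h\,x\cdot\nabla h)-\int|x|^2F_hh_t.$$
The pure power terms cancel, because $k=n/(p+1)$. With $\bar h=(|x|+\sqrt t)^{-\gamma}$, the right side is at most
$$C\int\Big(1+\frac{|x|^2}t\Big)(v^p\bar h+v^2\bar h^{p-1})\lesssim t^{-\gamma/2}\int v^p+t^{-1-\beta}\int|x|^{2-k}v^p+t^{-\gamma/k}\|v\|_2^2.$$
Since $v^p=(v^2)^{k/2}(v^{p+1})^{1-k/2}$, Hölder's inequality gives $\int v^p\lesssim Y^{k/2}$ and $\int|x|^{2-k}v^p\lesssim Y$. Thus
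$$I'+\||x|v_t\|_2^2\lesssim t^{-\gamma/2}I^{k/2}+t^{-1-\beta}I.$$
Gronwall's inequality gives $I^{1-k/2}\lesssim m$, that is, $Y\lesssim L^2$.

Since $t^{1-\gamma/2}\lesssim L^{2-k}$, integrating over $[T,2T]$ gives the weighted dissipation bound. Likewise $\int F_h|h_t|\lesssim t^{-1-\gamma/2}L^k+t^{-2}L^2\lesssim L^2/t^2$. ∎

## 6. There is at most one bubble

**Proposition 8.** *We have $N\le1$. If $N=1$, $n\ge5$ and the decay is fast, then $\lambda(t)$ has a limit in $(0,\infty)$.*

*Proof.* Assume $N\ge1$.

*Case $n\ge5$, fast decay.* Proposition 5(i) gives $\lambda_j\gtrsim1$, and Lemma 7 gives $\lambda_j+|\xi_j|\lesssim1$. So $N=1$ by Proposition 3(b). The function $|J|\exp(-C\int^td^2)$ is nonincreasing, so $\lambda$ converges.

*Case $n=5$, slow decay.* Take $\theta=\frac12$, so that $\kappa=-\frac14$ and $n-b-2=-\frac32$. On $B_{\sqrt t}$ we have $u\ge\alpha e^{t\Delta}g\gtrsim t^{-\gamma/2}$.

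Let $\lambda$ be the smallest scale, and define $\rho$ by $\rho^3=K\lambda^{3/2}t^{\gamma/2}$, with $K$ a large constant. Since $\lambda\lesssim m^2$ and $\gamma>\frac32$, we have $\lambda\le\rho=o(\sqrt t)$. On the annulus $\rho<r<2\rho$ around the corresponding centre, $w\le u/2$. Hence
$$D\gtrsim\rho^{-3/2}t^{-\gamma/4}\gtrsim|J|^3t^{-\gamma/2}.$$
Proposition 5(i) gives $(J^{-2})'\ge ct^{-\gamma/2}-Cd^2J^{-2}$. So $\min_j\lambda_j\gtrsim m^2=L$. Lemma 7 and Proposition 3(b) again give $N=1$.

*Case $n=3,4$.* Suppose $N\ge2$. Take $S=4T$ and $t\in[T,2T]$. Proposition 5(ii) gives
$$\int_T^{2T}D\,dt\lesssim T^{k\theta/2}. \tag{15}$$
Let $\rho=\lambda_1+\lambda_2+|\xi_1-\xi_2|\lesssim T^{1/2-c_0}$ and $B=B_{2\rho}(\xi_1)$.

We claim that the angle between $w_1^{\theta/2}$ and $w_2^{\theta/2}$ in $L^2(B)$ is bounded below. To see this, rescale to $\rho=1$ and $\xi_1=0$. These functions are multiples of $\varrho_i^{-k\theta}$, which depend continuously in $L^2(B)$ on the parameters, including at $\lambda_i=0$. If the angle tended to zero, the limits of $\varrho_1^2$ and $\varrho_2^2$ would be proportional, hence equal. Then $\xi_1=\xi_2$ and $\lambda_1=\lambda_2=\frac12$ in the limit, contradicting Proposition 3(b).

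Therefore $\sum_{i=1,2}\int_B(u^{\theta/2}-w_i^{\theta/2})^2\gtrsim\int_Bu^\theta$. On $B$ we have $\varrho_i\lesssim\rho$ and $u\ge\alpha e^{t\Delta}g\gtrsim T^{-n/2}$. Hence
$$D\gtrsim\chi_0\,\rho^{-2k(1-\theta)}T^{-n\theta/2},\qquad\int_T^{2T}D\,dt\gtrsim T^{k-(1-2c_0)(1-\theta)k-n\theta/2}.$$
As $\theta\to0$, the last exponent tends to $2c_0k>0$. For a small fixed $\theta$, this contradicts (15) as $T\to\infty$. ∎

If $N=0$, then $\|u(t)\|_{p+1}\to0$. Continuous dependence and (T4) then show that slightly larger values of $\alpha$ also give global solutions. Thus **the threshold solution has $N=1$**.

For $\alpha<\alpha^*$, comparison gives $u_\alpha\le(\alpha/\alpha^*)u_{\alpha^*}$. So $\limsup\|u_\alpha\|_{p+1}<\|W\|_{p+1}$, and $N=0$.

From now on $u=u_{\alpha^*}$. By Proposition 3(c) and Lemma 2, $u^{\lambda,\xi}\to W$ locally uniformly. There are no points with $u(x_\nu,t_\nu)\gtrsim\lambda^{-k}$, $t_\nu\to\infty$ and $|x_\nu-\xi|/\lambda\to\infty$. Otherwise Proposition 3(c) would fail for scales $\lambda\ll\ell_\nu\ll\min(|x_\nu-\xi|,\sqrt{t_\nu})$. Hence
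$$\|u(t)\|_\infty=(c_n+o(1))\lambda(t)^{-k}. \tag{16}$$
This proves the Theorem for $n\ge5$ with fast decay.

## 7. The rates

It remains to treat $n=3,4$, and $n=5$ with slow decay. Put
$$\phi=u-w,\qquad\mathcal N=u^p-w^p-pw^{p-1}\phi,\qquad\delta(t)=\|\phi\|_{p+1}+\sqrt t\,d+t^{-1/2}\|v\|_2.$$
We know that $\|\phi\|_{p+1}\to0$. Since $p>2$, we have $\|\mathcal N\|_{L^{(p+1)/p}(\Omega)}\lesssim\|\phi\|_{L^{p+1}(\Omega)}^2$ on any set $\Omega$.

For $n\le4$ we have $W\notin L^2$, so Proposition 3(a) gives
$$\lambda=o(\|v\|_2)=o(L). \tag{17}$$

### 7.1 Bounds on the remainder

**Lemma 9.** *Let $a=9/10$. For large $T$ and $t$, and all $\rho\ge\lambda$,*
$$\int_T^{2T}\delta^2dt\lesssim L(T)^2+T^{1-2\beta},\qquad\|\phi\|_{L^{p+1}(B_\rho(\xi))}\lesssim\min(1,\rho/\sqrt t)^a\,\delta.$$

*Proof.* We have
$$\phi-(-\Delta)^{-1}(pw^{p-1}\phi)=h+(-\Delta)^{-1}(\mathcal N-h^p-v_t).$$
After rescaling, the operator on the left is a fixed compact perturbation of the identity on $L^{p+1}$. By (T2) it is bounded below under the conditions (7). Hardy's inequality gives $\|v_t\|_{\dot H^{-1}}\lesssim\||x|v_t\|_2$. Absorbing $\mathcal N$, and then using the same equation for $v-w=\phi-h$, we find
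$$\|\phi\|_{p+1}+\|\nabla(v-w)\|_2\lesssim\||x|v_t\|_2+t^{-\beta}.$$

Let $E_W=\frac1n\|\nabla W\|_2^2$. Convexity gives $E\le E_W+\frac12\|\nabla(v-w)\|_2^2$. Proposition 3(d) and lower semicontinuity give $\liminf E\ge E_W$. By (5) and Lemma 7, for $t\in[T/2,T]$,
$$\int_T^\infty\|v_t\|_2^2\lesssim\|\nabla(v-w)(t)\|_2^2+L(T)^2/T.$$
Averaging in $t$ and using Lemma 7 proves the first estimate.

Suppose the second estimate fails along $t_\nu\to\infty$. Rescale to $(\lambda,\xi)=(1,0)$, so that $\sqrt{t_\nu}$ becomes $R_\nu\to\infty$. Let
$$\Omega_\nu=\max_{1\le\rho\le R_\nu}\rho^{-a}\|\phi\|_{L^{p+1}(B_\rho)},$$
attained at $\rho_\nu$. Then $R_\nu^{-a}\delta=o(\Omega_\nu)$, and consequently $\rho_\nu/R_\nu\to0$. Since $\mathcal L\phi=u_t-\mathcal N$, for $1\le\rho\le R_\nu$ we have
$$\|\mathcal L\phi\|_{L^{(p+1)/p}(B_\rho)}\le C(\rho/R_\nu)\delta+o(1)\Omega_\nu\rho^a=o(1)\Omega_\nu\rho^a.$$

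Put $f_\nu(y)=\rho_\nu^{k-a}\phi(\rho_\nu y)/\Omega_\nu$. Then $\|f_\nu\|_{L^{p+1}(B_\rho)}\le\rho^a$ for $1/\rho_\nu\le\rho\le R_\nu/\rho_\nu$, with equality at $\rho=1$.

Elliptic estimates give a subsequence converging in $L^2_{loc}$. Then $\Delta f_\nu$ converges in $L^{(p+1)/p}_{loc}$, so $f_\nu$ converges in $L^{p+1}_{loc}$. If $\rho_\nu\to\infty$, we apply this away from the origin and use the bound $\rho^a$ near it. In either case the limit $f$ is nonzero.

If $\rho_\nu\to\infty$, then $f$ is harmonic away from the origin and $|f|\lesssim|y|^{a-k}$. The singularity is removable, and $f$ is constant by Liouville's theorem. Since $a\ne k$, $f=0$.

If $\rho_\nu$ is bounded, a dilate of $f$ solves $\mathcal Lf=0$, grows sublinearly, and is orthogonal to the $\eta Z_i$. Expand it in spherical harmonics. In degrees $0$ and $1$, the regular solutions are multiples of the $Z_i$. In degree $l\ge2$, solutions behave like $r^l$ or $r^{2-n-l}$ at infinity, so these components lie in $\dot H^1$ and vanish by (T2). Orthogonality gives $f=0$. Both cases are contradictory. ∎

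Note that $L^2t^{-k/2}=m\,(L/\sqrt t)^k$ and $t^{1-2\beta-k/2}\lesssim m\,t^{-\beta}$. Summing Lemma 9 over dyadic intervals gives $c_1>0$ such that, for large $t_0$,
$$\int_{t_0}^T\delta^2t^{-k/2}dt\lesssim t_0^{-c_1}m(T),\qquad\int_{t_0}^\infty\frac\delta t\,dt\lesssim t_0^{-c_1}. \tag{18}$$

### 7.2 The identity with $\theta=1$

Now $Q=\varrho^{2-n}\mathcal N$, $\omega(q-1)=\varrho^{2-n}\phi$ and $\kappa=2-k$. Let $t_0\le t\le T<S\le2T$, and assume $\lambda^2\le s$ on $[t_0,T]$. Put $X=T^{-1/2}$ if $n=3$, and $X=1$ otherwise.

We estimate the first and last terms of (11). Note that $\chi+\varrho|\chi_r|\lesssim\chi_0e^{-r^2/8s}$. On a shell $\varrho\sim\rho$, Hölder's inequality gives
$$\int Q\lesssim\rho^{-k}\|\phi\|_{L^{p+1}(B_{2\rho}(\xi))}^2,\qquad d\int|\phi|\varrho^{1-n}\lesssim d\,\rho^{1-k}\|\phi\|_{L^{p+1}(B_{2\rho}(\xi))}.$$
By Lemma 9, the first term of (11), and the part of the last term with $r\le\sqrt t$, are bounded by
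$$C\chi_0\delta^2\sum_{\rho\text{ dyadic}}\rho^{-k}\min(1,\rho/\sqrt t)^{2a}e^{-c\rho^2/s}\lesssim\chi_0\delta^2t^{-k/2}\min(1,s/t)^{a-k/2}\lesssim X\delta^2t^{-k/2}.$$
For $n=3$, the last step uses $a-k/2\ge\frac12$.

For $r\ge\sqrt t$ we have $\chi+\varrho|\chi_r|\lesssim Xe^{-r^2/16S}$. The $\lambda'$ part there is $O(Xd\lambda\delta t^{-k/2})$. In the $\xi'$ part, symmetry lets us replace $\phi$ by $v+h$. The contribution of $v$ is $O(Xd\|v\|_2t^{-k/2})$. Both bounds are $O(X\delta^2t^{-k/2})$. Since $h\lesssim r^{-\gamma}$, the contribution of $h$ is at most
$$CXd\int_{\sqrt t}^\infty r^{-\gamma}e^{-r^2/16S}dr\lesssim X\,\frac\delta t\,m(T).$$

Integrating (11) and using (18),
$$J(T)-\int_{t_0}^T(\Phi_t+\mathcal R)\,dt=J(t_0)+O\big(t_0^{-c_1}Xm(T)\big). \tag{19}$$

**Lemma 10.** *Fix a large $t_0$, and let $T\to\infty$ with $S/T\to1$. Then $J(t_0)/(Xm(T))$ has a finite limit $\mu(t_0)$. For slow decay, $\mu(t_0)=c(n,\gamma)\alpha^*A>0$. For fast decay and $n\le4$, $\mu(t_0)\ge c_\epsilon t_0^{-\epsilon}$ for every $\epsilon>0$ and all large $t_0$.*

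*Proof.* For slow decay, Duhamel's formula gives $|x|^\gamma u(x,t_0)\to\alpha^*A$. The claim follows from (13) by integrating in polar coordinates.

For fast decay, $u(t_0)\varrho^{2-n}$ is integrable. By (13) and dominated convergence the limit exists. By Proposition 5(ii),
$$\mu(t_0)=(1+o(1))\int u(t_0)\varrho^{2-n}\qquad\text{as }t_0\to\infty.$$

To bound this integral below, fix $\theta<1$. Integrate Proposition 5(ii), with $S=2t_0$, from a fixed large time to $t_0$. This gives
$$\int\varrho^{-b}u(t_0)^\theta e^{-r^2/4t_0}\ge c_\theta>0.$$
By (8), at least $c_\theta/2$ comes from $r\ge\rho_0$, for some small fixed $\rho_0$. Hölder's inequality gives
$$\frac{c_\theta}2\le\Big(\int u\varrho^{2-n}\Big)^\theta\Big(\int_{r\ge\rho_0}r^{4-2n}e^{-r^2/4t_0}dx\Big)^{1-\theta}\lesssim\Big(\int u\varrho^{2-n}\Big)^\theta t_0^{(1-\theta)/2}.$$
Taking $\theta$ close to $1$ proves the claim. ∎

We will find a function $\Theta(T)$, independent of $t_0$, such that
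$$\limsup_{T\to\infty}|\Theta(T)-\mu(t_0)|\lesssim t_0^{-c_1}. \tag{20}$$
Letting $t_0\to\infty$ shows that $\Theta$ converges. By Lemma 10 its limit is positive, and equals $c(n,\gamma)\alpha^*A$ for slow decay.

### 7.3 Dimensions three and five

Let $\bar\lambda=\max_{[T/2,T]}\lambda$ and $S=T+K^2\bar\lambda^2$, with $K$ large and fixed. In both dimensions, (12) and Hölder's inequality give, with a constant $e_n>0$,
$$\Phi=e_n\sqrt\lambda\,\big(1+O(\lambda/\sqrt s)\big),\qquad|\Phi_t|+|\mathcal R|\lesssim(\lambda/s)^{3/2},\qquad\Big|\int\psi\phi\chi\Big|\lesssim\|\phi\|_{p+1}s^{1/4}.$$
Here we used $|\chi_r|\lesssim rs^{-3/2}$ for $n=3$, and $|\chi_r|\lesssim r^2s^{-3/2}$ for $n=5$. Therefore
$$J(T)=e_n\sqrt{\lambda(T)}+\big(O(K^{-1})+o(1)\big)\sqrt{\bar\lambda},\qquad\int_{T/2}^T(\lambda/s)^{3/2}dt\lesssim K^{-1}\sqrt{\bar\lambda}.$$
Also $\int_{t_0}^{T/2}(\lambda/s)^{3/2}dt=o(Xm(T))$. For $n=3$ this follows from (17), which says $\lambda^{3/2}=o(m)$. For $n=5$ it follows from $\sqrt\lambda\lesssim m$ and $\lambda=o(\sqrt t)$.

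Put $\Theta(T)=e_n\sqrt{\lambda(T)}/(Xm(T))$. Then (19) gives
$$|\Theta(T)-\mu(t_0)|\le Ct_0^{-c_1}+o(1)+\big(CK^{-1}+o(1)\big)\max_{[T/2,T]}\Theta.$$
For large $K$, applying this at the first time $\Theta$ reaches a large value shows that $\Theta$ is bounded. Letting $T\to\infty$ and then $K\to\infty$ gives (20).

By (16), $\|u(t)\|_\infty\sim C_*\sqrt t/m(t)$ for $n=3$, and $\|u(t)\|_\infty\sim C_*m(t)^{-3}$ for $n=5$.

### 7.4 Dimension four

Here $L=m$, so $\lambda=o(m)$ by (17). Take $S=T+m(T)^2$ and write $m=m(T)$. By (12) and Hölder's inequality,
$$|J(T)|\lesssim\|\phi\|_4\,m+\lambda\log(m/\lambda)=o(m).$$

We have $\chi_r/r=-\chi/2s$, $\int_0^\infty G_r\,dr=1$ and $|\mathcal R|\lesssim\|\phi\|_4\lambda/s$. So (12) gives, uniformly on $[T/2,T]$,
$$\Phi_t+\mathcal R=-(e_4+o(1))\frac\lambda s,\qquad e_4=\tfrac12c_4|\mathbb S^3|.$$
On $[t_0,T/2]$ the same quantity is $O(\lambda/s)$, and its integral is $o(m)$.

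Lemma 9 gives $\int_{T/2}^Td^2\lesssim m^2/T$. Hence, on $[T/2,T]$,
$$|\lambda(t)-\lambda(T)|\le m\min\Big(o(1),\,C\sqrt{(T-t)/T}\Big).$$
By dominated convergence, $\int_{T/2}^T|\lambda(t)-\lambda(T)|\,s^{-1}dt=o(m)$. The left side of (19) is therefore
$$(e_4+o(1))\,\lambda(T)\log(T/m^2)+o(m).$$
So (20) holds with $\Theta(T)=e_4\lambda(T)\log(T/m^2)/m$.

Finally, $\log(T/m^2)\sim\min(1,\gamma-1)\log T$. By (16), $\|u(t)\|_\infty\sim C_*\log t/m(t)$.

These are the rates in the table, and the dependence of $C_*$ on $\alpha^*A$ follows from Lemma 10. The Theorem is proved. ∎

## References

[Ar] S. Aryan, *Continuous-in-time bubbling for the energy-critical heat flow*, arXiv:2512.18840.

[BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).

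[CMR] C. Collot, F. Merle, P. Raphaël, *Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions*, Comm. Math. Phys. 352 (2017).

[dPMW] M. del Pino, M. Musso, J. Wei, *Infinite-time blow-up for the 3-dimensional energy-critical heat equation*, Anal. PDE 13 (2020).

[FK] M. Fila, J. R. King, *Grow up and slow decay in the critical Sobolev case*, Netw. Heterog. Media 7 (2012), 661–671.

[Ge] P. Gérard, *Description du défaut de compacité de l'injection de Sobolev*, ESAIM Control Optim. Calc. Var. 3 (1998).

[GK] Y. Giga, R. V. Kohn, *Characterizing blowup using similarity variables*, Indiana Univ. Math. J. 36 (1987).

[GV] V. Galaktionov, J. L. Vázquez, *Continuation of blow-up solutions of nonlinear heat equations in several space dimensions*, Comm. Pure Appl. Math. 50 (1997).

[Ha] J. Harada, *Dynamics near the ground state for the Sobolev critical Fujita type heat equation in 6D*, arXiv:2412.04049.

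[Is] M. Ishiwata, *On a potential-well type result and global bounds of solutions for semilinear parabolic equation involving critical Sobolev exponent*, RIMS Kôkyûroku 2082.

[JK] U. Jeong, T. Kim, *Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6*, arXiv:2609.27683.

[Ki] T. Kim, *No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions*, arXiv:2608.22447.

[KM1] K. Kim, F. Merle, *On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation*, Comm. Pure Appl. Math. 78 (2025).

[KM2] K. Kim, F. Merle, *Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation*, arXiv:2601.12517.

[Le] H. A. Levine, *Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$*, Arch. Rational Mech. Anal. 51 (1973).

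[LWZZ] Z. Li, J. Wei, Q. Zhang, Y. Zhou, *Long-time dynamics for the energy critical heat equation in $\mathbb R^5$*, Nonlinear Anal. (2024).

[QS] P. Quittner, P. Souplet, *Threshold, subthreshold and global unbounded solutions of superlinear heat equations*, arXiv:2504.11813.

[Tr] N. Trudinger, *Remarks concerning the conformal deformation of Riemannian structures on compact manifolds*, Ann. Scuola Norm. Sup. Pisa 22 (1968).

[We] F. Weissler, *Existence and non-existence of global solutions for a semilinear heat equation*, Israel J. Math. 38 (1981).

[WW] K. Wang, J. Wei, *Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation*, arXiv:2101.07186.

[WZ] J. Wei, Y. Zhou, *Some global solutions to the energy-critical semilinear heat equation* (2025).

[WZZ] J. Wei, Q. Zhang, Y. Zhou, *On Fila–King conjecture in dimension four*, arXiv:2210.04352.
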